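\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\ee}{\mathbf e}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\Tr}{Tr}

\title[Counting geodesic arcs on arithmetic surfaces]{A power saving for counting geodesic arcs on arithmetic hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The number of common perpendiculars from a closed geodesic to itself, of length at most $\cosh^{-1}X$, satisfies an asymptotic formula with error $O(X^{2/3})$. This was proved by Good in 1983, and Lekkas and Petridis conjecture the exponent $1/2+\epsilon$. We lower the exponent to $2/3-10^{-6}$ for every closed geodesic on every compact congruence surface, over an arbitrary totally real field. The same bound holds for two closed geodesics of commensurable lengths. The proof uses the circle method over the field of definition and finds cancellation between Kloosterman fractions with neighbouring moduli.
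\end{abstract}

\maketitle

\section{Counting double cosets on arithmetic Fuchsian groups}

Let $\Gamma\subset\mathrm{PSL}(2,\R)$ be a cocompact torsion-free Fuchsian group. Selberg counted the points of an orbit $\Gamma z$ in a hyperbolic disc of area about $X$, with error $O(X^{2/3})$. Good \cite{Good} obtained the same exponent when the two points are replaced by closed geodesics. We are concerned with this second problem.

Let $l_1,l_2$ be primitive closed geodesics on $\Gamma\backslash\mathbb H$. Choose $\tau_i\in\mathrm{SL}(2,\R)$ taking the imaginary axis to a lift of $l_i$, and let $H_i\subset\Gamma$ be the stabilizer of this lift. Put
\[
B(\gamma)=|ad+bc|,\qquad\text{where}\quad
\tau_1^{-1}\gamma\tau_2=\begin{bmatrix}a&b\\c&d\end{bmatrix}.
\]
With finitely many exceptions, a double coset $H_1\gamma H_2$ corresponds to a common perpendicular from $l_1$ to $l_2$ of length $\cosh^{-1}B(\gamma)$, see \cite[Lemma 1]{MMW}. The counting function and its main term are
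\begin{align*}
N(X,l_1,l_2)&=\#\{\gamma\in H_1\backslash\Gamma/H_2: B(\gamma)<X\},\\
M(X,l_1,l_2)&=\sum_{1/2<s_j\le1}\frac2\pi\gamma_1(s_j)\,\hat u_j(l_1)\hat u_j(l_2)X^{s_j}.
\end{align*}
Here $s_j(1-s_j)$ are the small Laplace eigenvalues, $\hat u_j(l)=\int_lu_j\,ds$ are the periods of real orthonormal eigenfunctions, and $\gamma_1$ is the quotient of Gamma functions in \cite[Th.~1.2]{LP}, with $\gamma_1(1)=1$. We set $E=N-M$, and write $E(X,l)$ when $l_1=l_2=l$.

Lekkas and Petridis \cite{LP} recovered Good's bound $E(X,l)\ll X^{2/3}$ from a relative trace formula. They also bounded $E(X,l)$ by $X^{1/2}\log X$ in mean square, and conjectured that $E(X,l)\ll X^{1/2+\epsilon}$. Voskou treated a refined count in \cite{Vo1} and proved an $\Omega$-result in \cite{Vo2}.

There has been recent progress on the neighbouring problems. For Heegner points of different discriminants on the modular surface, Chatzakos, Cherubini, Lester and Risager \cite{CCLR} gained a factor $(\log X)^{1/6}$ over Selberg's bound. Chatzakos and Dimakis \cite{CD} reached the exponent $1/2+\epsilon$ in the circle problem for almost every centre, and Voskou \cite{Vo3} did the same for a geodesic and almost every point. These last two results average over a point of the surface, and the present problem has no such parameter. We have found no improvement of Good's bound for $E(X,l)$ in the literature.

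\subsection{Statement of the results}
Let $F\subset\R$ be a totally real number field, and let $\mathcal A$ be a quaternion division algebra over $F$ which splits at the given real place and at no other real place. Fix an embedding $\mathcal A\subset M_2(\R)$ and an order $\mathcal R\subset\mathcal A$. For an integer $k\ge3$ let
\[
\Gamma(k)=\{x\in1+k\mathcal R:\nr x=1\},
\]
where $\nr$ is the reduced norm. We call $\Gamma$ a \emph{congruence group} if a conjugate of it contains the image of some $\Gamma(k)$ with finite index. The group of the Klein quartic is an example, with $F=\mathbb Q(\cos\frac{2\pi}7)$, see \cite{El}.

\begin{theorem}\label{main}
Let $\Gamma$ be a cocompact torsion-free congruence group. For every primitive closed geodesic $l$ we have
\[
E(X,l)=O\big(X^{2/3-10^{-6}}\big).
\]
The same bound holds for $E(X,l_1,l_2)$ whenever $\mathrm{len}(l_1)/\mathrm{len}(l_2)$ is rational. The implied constants depend on $\Gamma$ and the geodesics.
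\end{theorem}

We derive Theorem \ref{main} from the mean square bound in \cite{LP} and from the next result. It exhibits cancellation in intervals shorter than $X^{2/3}$, where taking absolute values on the spectral side of the relative trace formula gives none. Throughout the paper
\begin{equation}\label{YZ}
Z=X^{1/140000},\qquad Y=X^{2/3}Z^{-1/6}.
\end{equation}

\begin{theorem}\label{short}
Let $\Gamma,l_1,l_2$ be as in Theorem \ref{main}, and let $\psi_0\in C_c^\infty(\R)$ have integral zero. For every $\epsilon>0$, uniformly for $X/2\le x\le2X$,
\[
\sum_{\gamma\in H_1\backslash\Gamma/H_2}\psi_0\Big(\frac{B(\gamma)-x}{Y}\Big)\ll X^\epsilon\,\frac YZ .
\]
\end{theorem}

\begin{remark}
The saving does not depend on the field, the algebra, the level or the geodesics. It is very small and has not been optimized. The conjecture in \cite{LP} remains open. The method does not cover non-congruence groups or geodesics of incommensurable lengths.
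\end{remark}

\begin{remark}
We write the sum in Theorem \ref{short} as a Fourier coefficient of a product of two binary theta series. When $F=\mathbb Q$, the circle method and Poisson summation then lead to
\[
\sum_{c\approx X^{1/3}}\ \sum_{\substack{d\bmod c\\(d,c)=1}}e(-h\bar d/c)\,D(c,d)\tilde D(c,d),
\]
where $D,\tilde D$ are exponential sums of length about $X^{1/3}$. Square-root cancellation in $D$ and $\tilde D$ gives only Good's exponent. However, the frequencies of these sums lie on a curve. On a block of $R\times R$ neighbouring pairs $(c,d)$ they therefore have only about $R$ degrees of freedom. The $R^2$ fractions $\bar d/c$ in the block behave like independent variables, so $e(h\bar d/c)$ cannot correlate with $D\tilde D$. Proposition \ref{bilinear} makes this precise.
\end{remark}

\begin{remark}
Several ingredients come from earlier work. For particular groups over $\mathbb Q$, Hejhal and Voskou expressed the count through correlations of ideal counting functions, see \cite{Vo1}. We use Jutila's form of the circle method \cite{Ju}. The idea of giving it factorable moduli is due to Munshi \cite{Mu}; see also Xi \cite{Xi}, and Blomer and Li \cite{BL}, who combine it with a second dissection. Lemma \ref{fourth} is a spacing argument of the kind used by Bombieri and Iwaniec \cite{BI}. Lemma \ref{corr} is an instance of Heath-Brown's $q$-analogue of van der Corput's method \cite{HB}. Traces of powers are applied to Kloosterman sums with a single modulus by Pascadi \cite{Pa}.
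\end{remark}

\subsection{Structure of the paper}
Section \ref{prelim} contains the notation and the spectral input. In section \ref{geom} we reduce Theorem \ref{short} to Proposition \ref{thetaprop}, a statement about theta series. These series are transformed in section \ref{dual}. In section \ref{circle} we set up the circle method and bound its error. The saving is obtained in section \ref{moduli}, and the proofs are completed in section \ref{proofs}. The appendix lists three standard estimates.

\section{Preliminaries}\label{prelim}

From spectral theory we need only the following bound.

\begin{theorem}[{\cite[Th.~1.5]{LP}}]\label{meansq}
For $X\ge2$ we have $\int_X^{2X}|E(x,l)|^2dx\ll X^2\log^2X$.
\end{theorem}

\begin{remark}\label{pair}
The proof in \cite[\S7]{LP} gives the same bound for $E(x,l_1,l_2)$. Indeed, by \cite[Remark 6]{LP} the only change on the spectral side is that $\hat u_j^2$ becomes $\hat u_j(l_1)\hat u_j(l_2)$. The periods are used in two ways. Where Huber's bound for $\sum\hat u_j^2$ occurs, one first applies Cauchy--Schwarz. Where the large sieve \cite[Th.~1.3]{LP} occurs, one applies it for $l_1$ and puts $\hat u_j(l_2)$ into the coefficients. This remark is needed only for the second assertion of Theorem \ref{main}.
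\end{remark}

We take $X$ large and fix a small $\epsilon>0$. The notation $A\lesssim A'$ means $|A|\ll_\epsilon X^{O(\epsilon)}A'$. A quantity is \emph{negligible} if it is $O(X^{-j})$ for every $j$. Besides \eqref{YZ} we use the parameters
\begin{equation}\label{par}
\begin{gathered}
C=Y^{1/2},\qquad T=X/Y=CZ^{1/4},\qquad W=Z^{14},\\
\Delta_0=Z/Y,\qquad\Delta_1=W/Y,\qquad P=C^{1/3},\qquad R=C^{1/240}.
\end{gathered}
\end{equation}

Let $F$ have degree $n$, ring of integers $\OO$ and different $\mathfrak d$. The coordinates of $\xi\in F_\infty=F\otimes\R=\R^n$ are written $\xi_v$, with $v=1$ the place where $\mathcal A$ splits. Likewise $u_v$ denotes the $v$-th real component of a vector $u$ in an $F$-vector space. We put
\[
e(t)=e^{2\pi it},\qquad\ee(\xi)=e(\xi_1+\dots+\xi_n),\qquad\Nm\xi=|\xi_1\cdots\xi_n|.
\]
The \emph{denominator} of $\alpha\in F$ is the ideal $\mathfrak q=(\OO+\alpha\OO)^{-1}$, and $q$ is its norm. At most $q$ classes modulo $\OO$ have denominator $\mathfrak q$.

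We use the following facts without further reference. A \emph{box} is a product of intervals in $F_\infty$.
\begin{enumerate}
\item[(a)] A fixed $\OO$-lattice of rank $r$ has $O((\rho_1\cdots\rho_n)^r)$ non-zero points with $|u_v|\le\rho_v$ for all $v$.
\item[(b)] A coset of a fractional ideal $\mathfrak a$ has $O(1+\mathcal V/\Nm\mathfrak a)$ points in a box of volume $\mathcal V$. It has $\asymp\mathcal V/\Nm\mathfrak a$ such points if this ratio is large enough.
\item[(c)] If $Q$ is an anisotropic binary quadratic form over $F$ and $m\in F$, a fixed lattice has $\lesssim1$ points with $Q(u)=m$ and all $|u_v|\le X^{O(1)}$.
\end{enumerate}
For (a) and (b), multiply by a unit to make the sides comparable, having first moved $\mathfrak a$ into a finite set of class representatives. For (c), note that $Q$ is a multiple of the norm form of a quadratic extension. The divisor bound leaves $\lesssim1$ choices for the ideal $(u)$, and each has $(\log X)^{O(1)}$ generators of the given size.

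\section{From double cosets to theta series}\label{geom}

\begin{defn}
Let $(V,Q)$ be an anisotropic binary quadratic space over $F$ which is positive definite at every $v\ge2$. Suppose that $Q=\pm u^+u^-$ at $v=1$, for real coordinates $(u^+,u^-)$. Let $\phi$ be the indicator function of a coset of an $\OO$-lattice, on which $Q$ takes values in $\OO$. For $\psi,\chi\in C_c^\infty(\R)$ and $\pm y_0\asymp X$ put
\[
\Phi(u^+,u^-)=\psi\Big(\frac{\pm u^+u^--y_0}{Y}\Big)\chi\Big(\frac12\log\frac{u^+}{u^-}\Big)\qquad(u^+,u^->0),
\]
and $\Phi=0$ elsewhere. The \emph{short theta series} with centre $y_0$ and profile $\psi$ is
\[
f(\xi)=\sum_{u\in V}\phi(u)\Phi(u_1)\,\ee(\xi Q(u))\prod_{v\ge2}e^{-2\pi Q(u)_v},\qquad\xi\in F_\infty/\OO.
\]
\end{defn}

All data other than $X$ and $y_0$ are fixed, and tori carry the Haar probability measure. By Parseval's identity,
\begin{equation}\label{L2}
\|f\|_2^2\lesssim Y.
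\end{equation}

\begin{proposition}\label{thetaprop}
Fix $0\ne h\in\OO$. Let $f,\tilde f$ be short theta series whose centres and profiles satisfy
\begin{equation}\label{hyp}
y_0+\tilde y_0=h_1,\qquad\int_\R\psi(t)\tilde\psi(-t)\,dt=0.
\end{equation}
Then
\[
\int_{F_\infty/\OO}f(\xi)\tilde f(\xi)\ee(-h\xi)\,d\xi\lesssim Y/Z.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{short}, assuming Proposition \ref{thetaprop}]
Every $\gamma$ in the sum has $abcd>0$. Put $t=\frac12\log|a/d|$ and $t'=\frac12\log|b/c|$. The generators of $H_1$ and $H_2$ translate $(t,t')$ by $\frac12\mathrm{len}(l_1)(1,1)$ and $\frac12\mathrm{len}(l_2)(1,-1)$. The lattice spanned by these vectors contains $(\ell\mathbb Z)^2$, where $\ell$ is a common multiple of the lengths. Choose $\chi\in C_c^\infty(\R)$ with $\sum_{j\in\mathbb Z}\chi(t+j\ell)=1$. The sum in the theorem is then a constant multiple of
\begin{equation}\label{unfold}
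\sum_{\gamma\in\Gamma}\psi_0\Big(\frac{B(\gamma)-x}Y\Big)\chi(t)\chi(t').
\end{equation}
Split $\Gamma$ into cosets $\Gamma(k)\gamma_j$ and put $\tau=\gamma_j\tau_2$. It suffices to treat the sum over $\gamma\in\Gamma(k)$, with $a,b,c,d$ now the entries of $g=\tau_1^{-1}\gamma\tau$.

The lengths are commensurable and $\Gamma(k)$ has finite index. Taking even powers of the generators of $H_1$ and $\gamma_jH_2\gamma_j^{-1}$, we find a diagonal matrix $\delta\ne\pm1$ such that
\[
\varpi=\tau_1\delta\tau_1^{-1}\in\Gamma(k),\qquad\varpi'=\tau\delta\tau^{-1}\in\Gamma(k).
\]
By the Skolem--Noether theorem, $\varpi'=r\varpi r^{-1}$ for some $r\in\mathcal A^\times$. Put $h=\nr r$. The matrix $\delta'=\tau^{-1}r\tau_1$ commutes with $\delta$, so it is diagonal, and its determinant is $h_1$.

Let $V=F(\varpi)$ and let $\tilde V$ be its orthogonal complement in $\mathcal A$. Denote by $Q,\tilde Q$ the restrictions of $\nr$. They are anisotropic, and positive definite at $v\ge2$. Write $\gamma r=u+\tilde u$. Since $\tau_1^{-1}\gamma r\tau_1=g\delta'$, the vectors $u$ and $\tilde u$ correspond to the diagonal and antidiagonal parts of $g\delta'$. Thus $(a,d)$ and $(b,c)$ are real coordinates on $V$ and $\tilde V$ at $v=1$, and
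\[
Q(u)_1=h_1ad,\qquad\tilde Q(\tilde u)_1=-h_1bc.
\]
The element $\gamma r$ runs over the solutions of $Q(u)+\tilde Q(\tilde u)=h$ in $r+k\mathcal Rr$. This coset is a finite disjoint union of products of a lattice coset in $V$ with one in $\tilde V$. After multiplying $r$ by a positive integer, we may assume that $Q$ and $\tilde Q$ are integral on all of them.

Fix one such product and the signs of $a,b,c,d$, and let $\pm$ be the sign of $ad$. As $B=\pm(2ad-1)$, the first weight in \eqref{unfold} equals $\psi((Q(u)_1-y_0)/Y)$, where
\[
\psi(s)=\psi_0(\pm2s/h_1),\qquad y_0=h_1(1\pm x)/2.
\]
Let $\tilde y_0=h_1-y_0$, and choose $\tilde\psi$ with $\tilde\psi(-s)=1$ on the support of $\psi$. Then \eqref{hyp} holds, and inserting $\tilde\psi((\tilde Q(\tilde u)_1-\tilde y_0)/Y)$ does not alter the sum. The product of the Gaussian weights is constant on the quadric. So our sum is a constant multiple of the integral in Proposition \ref{thetaprop}.
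\end{proof}

\section{The dual side}\label{dual}

From here on $a,b,c,d$ denote elements of $F$. For a Schwartz function $\Psi$ on $V\otimes_{\mathbb Q}\R$, let $\hat\Psi$ be its unitary Fourier transform for the bilinear form attached to $Q$.

\begin{lem}\label{poisson}
There are a positive integer $\nu$ and finitely many bounded functions $\phi^*$ on $V$, supported in a lattice on which $Q$ takes values in $\mathfrak M=(\nu\mathfrak d)^{-1}$, with the following properties.
\begin{enumerate}
\item[(i)] To each $\alpha\in F/\OO$ one can attach $c\in\OO$, $d\in\nu^{-1}\OO$ and one of the $\phi^*$ so that, for all $\Psi$,
\begin{equation}\label{transf}
\sum_u\phi(u)\ee(\alpha Q(u))\Psi(u)=\frac1{\Nm c}\sum_u\phi^*(u)\,\ee\Big(-\frac dcQ(u)\Big)\hat\Psi\Big(\frac uc\Big).
\end{equation}
The element $c$ depends only on $\mathfrak q$, each $c$ comes from $O(1)$ ideals $\mathfrak q$, and $c_1\asymp q$, $|c_v|\asymp1$ for $v\ge2$. Given $\mathfrak q$, the class of $d/c$ modulo $\OO$ determines $\alpha$.
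\item[(ii)] Let $c\equiv1\pmod\nu$ be totally positive, and let $a,d\in\nu\OO$ satisfy $ad\equiv1\pmod c$. Then \eqref{transf} holds for $\alpha=a/c$ with these $c,d$, and with $\phi^*$ independent of $a,c,d$.
\end{enumerate}
Any multiple of $\nu$ has the same properties.
\end{lem}

\begin{proof}
We use the Weil representation of $\mathrm{SL}_2$ over the adeles of $F$ attached to $V$, see \cite{We} and \cite[\S1]{JL}. Summation over $V$ is invariant under $\mathrm{SL}_2(F)$, and $\phi$ has an open stabilizer in the finite adelic group. At infinity, $\left[\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right]$ multiplies by $\ee(sQ(u))$. The matrix $\left[\begin{smallmatrix}0&1/c\\-c&0\end{smallmatrix}\right]$ sends $\Psi(u)$ to $(\Nm c)^{-1}\hat\Psi(-u/c)$, times a root of unity depending only on the signs of $c$. For $ad-bc=1$ we apply
\[
\begin{bmatrix}d&-b\\-c&a\end{bmatrix}
=\begin{bmatrix}1&-d/c\\0&1\end{bmatrix}
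\begin{bmatrix}0&1/c\\-c&0\end{bmatrix}
\begin{bmatrix}1&-a/c\\0&1\end{bmatrix}
\]
and obtain \eqref{transf} with $\alpha=a/c$. If the entries have bounded denominators, the matrix lies in a fixed compact subset of the finite adelic group, so only finitely many $\phi^*$ occur. In (ii) the matrix is integral and fixed modulo $\nu$. Hence $\phi^*$ is fixed when $\nu$ is sufficiently divisible.

For (i), write $\mathfrak{qg}=(c)$ with $\mathfrak g$ in a fixed finite set of integral ideals, and adjust the size and sign of $c$ by a unit. With $a=\alpha c$ we have $a\OO+c\OO=\mathfrak g$, so $ad-bc=1$ for some $b,d\in\mathfrak g^{-1}$. If $a',b',d'$ belong to a second $\alpha'$ with the same denominator, then
\[
a-a'=aa'(d'-d)+c(a'b-ab'),
\]
which gives the last claim of (i).
\end{proof}

We take one $\nu$ for both $f$ and $\tilde f$ and put $\T=F_\infty/\nu\OO$. The characters of $\T$ are $\ee(m\xi)$, $m\in\mathfrak M$.

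Apply \eqref{transf} to $f(\alpha+\beta)$ with $\beta\in F_\infty$. At $v\ge2$ we transform a Gaussian. At $v=1$ we integrate in the coordinates $|y|^{1/2}(e^t,e^{-t})$. The result is
\begin{multline}\label{voronoi}
f(\alpha+\beta)=\frac1{\Nm c}\sum_u\phi^*(u)\,\ee\Big(-\frac dcQ(u)\Big)
\prod_{v\ge2}\frac i{\beta_v+i}\,e\Big(\frac{-Q(u)_v}{c_v^2(\beta_v+i)}\Big)\\
\times\int_\R\psi\Big(\frac{y-y_0}Y\Big)e(\beta_1y)\,\sigma\Big(\frac{|y|^{1/2}u_1}{c_1}\Big)dy,
\end{multline}
with $\sigma$ as in \eqref{sigma}. Suppose that $\Delta\ge\Delta_0$ and $|\beta_1|\le2\Delta$, and that $q,\Delta,|\beta_v|\le X^{O(1)}$. With negligible error we may then restrict the sum to
\begin{equation}\label{trunc}
|u_1|\ll qX^{1/2}\Delta,\qquad|u_v|\le X^{\epsilon/3}|\beta_v+i|\quad(v\ge2).
\end{equation}
If $\beta_1\in[\Delta,2\Delta]$, we may also require $|u_1|\asymp qX^{1/2}\Delta$. To see this, observe that the $y$-integral is the Fourier transform of $\Phi\,e(\beta_1Q)$ at $u_1/c_1$. Each derivative of $\Phi$ costs $X^{1/2}/Y$, while the gradient of $\beta_1Q$ has size $|\beta_1|X^{1/2}$. Outside the stated ranges, each integration by parts therefore gains $O((Y\Delta+Y|u_1|/(qX^{1/2}))^{-1})$, and $Y\Delta\ge Z$.

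In the rest of this section we assume
\begin{equation}\label{MU}
\Delta\in\{\Delta_0,\Delta_1\},\quad CZ^{-2}\ll S\ll CZ,\qquad M=S^2X\Delta^2,\quad U=X\Delta.
\end{equation}
In particular $S\ll U$. A \emph{dual sum} of length $M$ is a function
\[
D(\xi,\lambda)=\sum_{m\in\mathfrak M}a_m\,\ee(m\xi)\,e(\lambda|m_1|^{1/2}),\qquad(\xi,\lambda)\in\T\times\R,
\]
where $|a_m|\le1$, and $m$ is restricted by the conditions that $m_1$ has a fixed sign, $|m_1|\asymp M$, and $|m_v|\le X^\epsilon$ for $v\ge2$.

\begin{lem}\label{model}
Fix $\phi^*$ and $\beta\in[\Delta,2\Delta]\times[-1,1]^{n-1}$. For all $\alpha,c,d$ as in Lemma \ref{poisson}, with this $\phi^*$ and with $c_1\asymp S$, $|c_v|\asymp1$ $(v\ge2)$, we have
\[
f(\alpha+\beta)=\frac Y{SU^{1/2}}\int\varepsilon_\tau(c)\,D_\tau\Big(\frac dc,\frac{\kappa_\tau}{c_1}\Big)d\mu(\tau)+O(X^{1/5}).
\]
Here $\mu$ is a measure of mass $\lesssim1$, the $D_\tau$ are dual sums of length $M$, $|\kappa_\tau|\asymp X^{1/2}$ and $|\varepsilon_\tau(c)|\le1$. None of $\mu,D_\tau,\kappa_\tau$ depends on $c$ or $d$.
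\end{lem}

\begin{proof}
Insert \eqref{stat} in the truncated formula \eqref{voronoi}. There are $\lesssim M$ terms, and the argument of $\sigma$ has size $U$. So the error is
\[
\lesssim YS^{-1}MU^{-3/2}=YS\Delta^{1/2}X^{-1/2}\ll X^{1/6}Z^8.
\]
Put $m=-Q(u)$. The main term of $\sigma$ is a sum over two signs of
\[
c_1^{1/2}|ym_1|^{-1/4}\,e\big(\pm2|ym_1|^{1/2}/c_1\big)
\]
times a bounded function of $u$. This function vanishes unless $m_1$ has a fixed sign and $|m_1|\asymp M$, and then the amplitude is $\asymp U^{-1/2}$.

It remains to separate $c_v$ from $m_v$ for $v\ge2$. We use
\[
e^{-w}=\frac1{2\pi i}\int_{(\epsilon)}\Gamma(z)w^{-z}dz,\qquad w=\frac{2\pi iQ(u)_v}{c_v^2(\beta_v+i)}.
\]
We have $|\arg w|\le\pi/4$, and $|w|\ge X^{-1}$ since $\Nm m\gg1$. The integral of the absolute value is therefore $\lesssim1$. Let $\tau$ consist of $y$, the sign and the variables $z$, and put $\kappa_\tau=\pm2|y|^{1/2}$. Collecting the $\lesssim1$ vectors $u$ with a given $m$ completes the proof.
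\end{proof}

\begin{lem}\label{fourth}
Let $D$ be a dual sum of length $M$ and $|\kappa|\asymp X^{1/2}$. Then
\begin{align}
\frac1S\int_S^{2S}\!\!\int_\T|D(\xi,\kappa/s)|^4d\xi\,ds&\lesssim M^2(1+M/U),\label{fourthcont}\\
\sum_{\substack{\alpha\in F/\OO\\q\asymp S}}|D(d/c,\kappa/c_1)|^4&\lesssim M^2(M+S)(M+U),\label{fourthdisc}
\end{align}
where $c,d$ are attached to $\alpha$ by Lemma \ref{poisson}(i).
\end{lem}

\begin{proof}
Let $\Lambda=X^{1/2}/S=UM^{-1/2}$. We first average $|D|^4$ over $\xi\in\T$ and over $\lambda$ in any interval of length $\Lambda$. Majorize the interval by a Fej\'er kernel and expand. The average is bounded by a constant times the number of quadruples $m,m+k,m+k',m+k+k'$ in the support with
\[
|m_1|^{1/2}-|m_1+k_1|^{1/2}-|m_1+k_1'|^{1/2}+|m_1+k_1+k_1'|^{1/2}\ll\Lambda^{-1}.
\]
The left side has size $|k_1k_1'|M^{-3/2}$, so $|k_1k_1'|\ll M^2/U$. There are $\lesssim M$ pairs with $kk'=0$, and a dyadic decomposition gives $\lesssim M^2/U$ other pairs. The average is thus $\lesssim M^2(1+M/U)$, and \eqref{fourthcont} follows.

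The frequencies of $D$ are bounded by $O(M),X^\epsilon,\dots,X^\epsilon,O(M^{1/2})$. Hence $D=D*\mathcal K$ for a Schwartz kernel $\mathcal K$ of bounded $L^1$-norm on the reciprocal scales, and $|D|^4\ll|D|^4*|\mathcal K|$. For a point $(d/c,\kappa/c_1)$ in a given cell of this size, $c_1$ lies in an interval of length $O(S/U)=O(1)$. Then $d$ lies, modulo $\nu c$, in a box of volume $O(S/M)$. So each cell holds $O(1+S/M)$ points, and all points have $|\kappa/c_1|\ll\Lambda$. The sum in \eqref{fourthdisc} is therefore
\[
\lesssim(1+S/M)\,M^{3/2}\cdot\Lambda M^2(1+M/U)=M^2(M+S)(M+U).\qedhere
\]
\end{proof}

\section{The circle method}\label{circle}

\subsection{The moduli}
Let $\mathcal C$ be the set of $c\in\OO$ in the box $[C,2C]\times[1,2]^{n-1}$ such that $c\equiv1\pmod\nu$, and such that some prime ideal $\mathfrak p$ of degree one with $P\le\Nm\mathfrak p\le2P$ divides $c$ exactly once. For each $c$ we fix one such ideal $\mathfrak p(c)$. Each admissible $\mathfrak p$ gives $\asymp C/P$ elements $c$, and each $c$ arises from $O(1)$ ideals. By the prime ideal theorem $|\mathcal C|\gg C/\log C$, so
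\[
L=\sum_{c\in\mathcal C}|(\OO/c)^\times|\gg C^{2-\epsilon}.
\]
A starred sum runs over the classes in $\nu\OO/\nu c\OO$ coprime to $c$.

Fix a smooth probability density $\omega_0$ supported in $[1,2]\times[-1,1]^{n-1}$, and put $\omega(\beta)=\Delta_1^{-1}\omega_0(\beta_1/\Delta_1,\beta_2,\dots,\beta_n)$. Define a function $\mathcal I\ge0$ on $\T$ by requiring, for all continuous $G$,
\begin{equation}\label{defI}
\int_\T G(\xi)\mathcal I(\xi)\,d\xi=\frac1L\sum_{c\in\mathcal C}\sideset{}{^*}\sum_a\int_{F_\infty}G\Big(\frac ac+\beta\Big)\omega(\beta)\,d\beta.
\end{equation}

\begin{lem}\label{jutila}
We have $\mathcal I\lesssim1$, $\partial\mathcal I/\partial\xi_1\lesssim Y/W$ and $\|1-\mathcal I\|_2\lesssim W^{-1/2}$.
\end{lem}

\begin{proof}
Each fraction $a/c$ occurs $O(1)$ times, and the difference of two distinct fractions has norm $\gg C^{-2}$. A box of volume $O(\Delta_1)$ thus contains $O(C^2\Delta_1)$ of them. This proves the first two bounds.

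The constant Fourier coefficient of $\mathcal I$ is $1$. For $0\ne m\in\mathfrak M$, the Ramanujan sum $\sum_a^*\ee(ma/c)$ is bounded by the norm of $\gcd(c,m\nu\mathfrak d)$. Its sum over $c$ is therefore $O(C)$ times the number of divisors of $m\nu\mathfrak d$. As $\hat\omega$ decays rapidly outside a box of volume $\Delta_1^{-1}$, Parseval's identity gives $\|1-\mathcal I\|_2^2\lesssim C^2L^{-2}\Delta_1^{-1}\lesssim W^{-1}$.
\end{proof}

\subsection{Major and minor arcs}
The function $f$ is large near fractions of small denominator, so Lemma \ref{jutila} alone does not allow us to replace $1$ by $\mathcal I$. Write $J=\prod_{v\ge2}|\beta_v+i|$, and for $\alpha\in F$ define
\[
\mathcal M_\alpha=\big\{\alpha+\beta:\ qJ\max(\Delta_0,|\beta_1|)\le(CZ)^{-1}\big\}.
\]
This set is empty unless $q\le CZ^{-2}$. The arcs are disjoint, since a common point $\alpha+\beta=\alpha'+\beta'$ with $\alpha\ne\alpha'$ would give
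\[
1\le qq'\,\Nm(\beta-\beta')\le2^n\Delta_0^{-1}(CZ)^{-2}=2^nZ^{-3}.
\]
Let $\mathcal M\subset\T$ be the image of their union. On $\mathcal M_\alpha$ let $f^0$ be the term $u=0$ of \eqref{voronoi}, with $c,d$ from Lemma \ref{poisson}(i).

\begin{lem}\label{major}
We have $\int_{\mathcal M}|f-f^0|^2d\xi\lesssim YZ^{-2}$.
\end{lem}

\begin{proof}
Fix $\mathfrak q$ and $\beta_2,\dots,\beta_n$, and use \eqref{trunc} with $\Delta=(qJCZ)^{-1}\ge\Delta_0$. Then $|u_1|\ll X^{1/2}/(JCZ)$, and $Q(u)$ lies in a box of volume $\lesssim TZ^{-2}$. Since $\sigma(u)\ll|u|^{-1/2}$, in this range
\[
\sum_{u\ne0}\Big|\phi^*(u)\,\sigma\Big(\frac{|y|^{1/2}u_1}{c_1}\Big)\Big|^2\lesssim\frac q{X^{1/2}}\cdot J^2\cdot\frac{X^{1/2}}{JCZ}=\frac{qJ}{CZ}.
\]
After truncating, extend the $\beta_1$-integral to $\R$ and apply Plancherel's theorem. Next extend the sum over $\alpha$ to all $d\in\nu^{-1}\OO/\nu c\OO$. Orthogonality yields a factor $O(q)$ and the condition $Q(u)-Q(u')\in\nu c\mathfrak d^{-1}$, which leaves $\lesssim1+T/(qZ^2)$ vectors $u'$ for each $u$. The contribution of $\mathfrak q$ and $\beta_2,\dots,\beta_n$ is thus
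\[
\lesssim\frac Y{q^2J^2}\cdot q\Big(1+\frac T{qZ^2}\Big)\frac{qJ}{CZ}=\frac Y{JCZ}\Big(1+\frac T{qZ^2}\Big).
\]
The integral of $J^{-1}$ over $J\le C$ is $\lesssim1$. Summing over the ideals with $q\le CZ^{-2}$ gives $\lesssim YZ^{-3}(1+T/C)\ll YZ^{-2}$.
\end{proof}

\begin{lem}\label{minor}
We have $\int_{\T\setminus\mathcal M}|f|^4d\xi\lesssim Y^2Z^{12}$.
\end{lem}

\begin{proof}
We claim that every $\xi$ outside the major arcs can be written as $\alpha+\beta$ with
\begin{equation}\label{cover}
CZ^{-2}\ll q\ll CZ,\qquad\beta\in[\Delta_0,2\Delta_0]\times[-1,1]^{n-1}.
\end{equation}
Consider the lattice in $(\R^2)^n$ whose points, indexed by $(r,s)\in\OO^2$, have components
\[
\big(\Delta_0^{1/2}r_1,\ \Delta_0^{-1/2}(r_1\xi_1-s_1)\big),\qquad(r_v,\ r_v\xi_v-s_v)\quad(v\ge2).
\]
Its covolume is constant. For a non-zero point, the product of the lengths of the components is at least $\Delta_0^{-1/2}(CZ)^{-1}=Z^{-3/2}$. This is clear if $r=0$, and otherwise it follows from $\xi\notin\mathcal M_{s/r}$. So the successive minima satisfy $\lambda_1\ge\rho^{-1}$, where $\rho=Z^{3/(2n)}$. Among $n+1$ linearly independent points, two are independent over $F$. Multiplying them by an integral basis of $\OO$ shows that $\lambda_{2n}\ll\lambda_{n+1}$. Minkowski's second theorem now gives $\lambda_{2n}\ll\rho$.

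Hence, for a large constant $A$, there is a lattice point within $O(\rho)$ of the point with components $(A\rho,\frac32A\rho),(A\rho,0),\dots,(A\rho,0)$. For $\alpha=s/r$ the difference $\beta=\xi-\alpha$ lies in the required box, and $q\le\Nm r\ll\rho^n\Delta_0^{-1/2}=CZ$. The lower bound for $q$ holds because $\xi\notin\mathcal M_\alpha$. This proves \eqref{cover}.

Split into dyadic ranges $q\asymp S$. Apply Lemma \ref{model} with $\Delta=\Delta_0$, then H\"older's inequality and \eqref{fourthdisc}. Here $U=TZ$ and $M=S^2U\Delta_0\ll TZ^4$. Each range contributes
\[
\lesssim\Delta_0\frac{Y^4}{S^4U^2}M^2(M+S)(M+U)+\Delta_0S^2X^{4/5}\ll\Delta_0^3Y^4T^2Z^8=Y^2Z^{23/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{replace}
Under the hypotheses of Proposition \ref{thetaprop},
\[
\int_\T f(\xi)\tilde f(\xi)\ee(-h\xi)\big(1-\mathcal I(\xi)\big)d\xi\lesssim Y/Z.
\]
\end{proposition}

\begin{proof}
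By Lemmas \ref{jutila} and \ref{minor}, the set $\T\setminus\mathcal M$ contributes $\lesssim YZ^6W^{-1/2}=Y/Z$. By \eqref{L2} and Lemma \ref{major}, replacing $f\tilde f$ by $f^0\tilde f^0$ on $\mathcal M$ costs $\lesssim Y/Z$.

Put $\check\psi(s)=\int\psi(t)e(st)dt$, and let $\Xi$ be the product of $\check\psi$ and the corresponding transform of $\tilde\psi$. Fix $\alpha$ and $\beta_2,\dots,\beta_n$. By \eqref{hyp} we have $\int_\R\Xi=0$ and
\[
f^0\tilde f^0(\alpha+\beta)\,\ee(-h(\alpha+\beta))=A_0Y^2\,\Xi(Y\beta_1),
\]
where $A_0\ll(qJ)^{-2}$ is independent of $\beta_1$. The range of $\beta_1$, if not empty, contains $[-Z/Y,Z/Y]$. So the integral of $\Xi(Y\beta_1)$ over it is negligible. Also, $1-\mathcal I$ differs from its value at $\beta_1=0$ by $\lesssim Y|\beta_1|/W$. The $\beta_1$-integral is therefore $\lesssim Y/(q^2J^2W)$. Integrating over the other $\beta_v$ and summing over $\alpha$ gives $\lesssim Y/W$.
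\end{proof}

\section{Cancellation between neighbouring moduli}\label{moduli}

In this section we take $S=C$ and $\Delta=\Delta_1$ in \eqref{MU}, so that $M=TW^2$ and $U=TW$. For $c\in\mathcal C$ and $d\in\nu\OO$ coprime to $c$, define the Kloosterman fraction
\[
K_c(d)=\ee(-ha/c),\qquad a\in\nu\OO,\quad ad\equiv1\pmod c.
\]
We put $K_c(d)=0$ if $d$ is not coprime to $c$. Superscripts on $c,d,k,t$ below are indices.

\begin{lem}\label{corr}
Let $c^1,\dots,c^4\in\mathcal C$ have first coordinates in an interval of length $O(R)$, and suppose that at least three of them are distinct. There is a random variable $k\in\OO\cap([-5C,5C]\times[-5,5]^{n-1})$ such that
\[
\mathbb E\,\ee(\zeta k)\prod_{j=1}^4K^{\pm}_{c^j}(d^j+\nu k)\ll P^{-1/16}
\]
uniformly in $\zeta\in F_\infty$ and $d^j\in\nu\OO$. Each factor $K^\pm$ may be either $K$ or $\overline K$.
\end{lem}

\begin{proof}
Write $(c^j)=\mathfrak p_j\mathfrak r_j$ with $\mathfrak p_j=\mathfrak p(c^j)$, and identify $\OO/\mathfrak p_j$ with $\mathbb F_{p_j}$. If $c^i\ne c^j$, then $0<\Nm(c^i-c^j)\ll R=o(P)$, so $\mathfrak p_i\nmid c^j$. Call $i$ \emph{isolated} if $c^i$ occurs only once in the list. For isolated $i$, the prime $\mathfrak p_i$ differs from the other $\mathfrak p_j$ and divides no $\mathfrak r_j$.

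By the Chinese remainder theorem, the $j$-th factor equals $\eta_j(k)b_j(k)$. Here $|b_j|\le1$, the function $b_j$ is periodic modulo $\mathfrak r_j$, and
\[
\eta_j(k)=e\big(g_j(k+d^j/\nu)^{-1}/p_j\big),
\]
with the inverse taken in $\mathbb F_{p_j}$ and the value $0$ at the pole. We have $g_j\ne0$ in $\mathbb F_{p_j}$ because $\mathfrak p_j\nmid h\nu\mathfrak d$. Put $\eta=\eta_1\eta_2\eta_3\eta_4$.

Let $\mathcal B=[-C,C]\times[-1,1]^{n-1}$, and take $k=k^0+k^1+\dots+k^4$ with independent summands. For $1\le j\le4$, let $k^j$ be uniform on $\mathfrak r_j\cap\mathcal B$, which has $\asymp P$ elements. Let $k^0\in\OO$ have weight proportional to a fixed smooth bump function rescaled to $\mathcal B$. Then $b_j(k)$ does not depend on $k^j$, and $\ee(\zeta k)$ is a product of functions of one summand each. Apply \eqref{box} for fixed $k^0$, and then H\"older's inequality. The sixteenth power of our expectation is at most
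\begin{equation}\label{cube}
\mathbb E\,\big|\mathbb E_{k^0}\Pi(k^0)\big|,\qquad
\Pi(k^0)=\prod_{\iota\in\{0,1\}^4}\eta^{(\iota)}\Big(k^0+\sum_{j=1}^4k^{j,\iota_j}\Big),
\end{equation}
in the notation of \eqref{box}.

Put $t^j=k^{j,1}-k^{j,0}$. If $i$ is isolated, each class modulo $\mathfrak p_i\mathfrak r_j$ has $O(1)$ points in $\mathcal B$. So, outside an event of probability $O(1/P)$, no $t^j$ is divisible by an isolated $\mathfrak p_i$. In this case the $\mathfrak p_i$-factor of $\Pi$ is, apart from a translation and at most sixteen zeros, a non-trivial additive character of $\mathbb F_{p_i}$ evaluated at
\[
\sum_{\iota\in\{0,1\}^4}\frac{(-1)^{\iota_1+\dots+\iota_4}}{z+\iota_1t^1+\dots+\iota_4t^4}.
\]
The residues of this rational function of $z$ are the coefficients of $\prod_j(1-[t^j])$ in the group ring $\mathbb Z[\mathbb F_{p_i}]$. They are integers of absolute value at most $8$. They do not all vanish, since $\prod_j(1-e(t^j/p_i))\ne0$. By \eqref{weil}, every normalized Fourier coefficient of the $\mathfrak p_i$-factor is $O(P^{-1/2})$.

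Let $\mathfrak P$ be the product of the distinct $\mathfrak p_j$. The function $\Pi$ is periodic modulo $\mathfrak P$, and its Fourier coefficients factor over these primes. Poisson summation gives
\[
\mathbb E_{k^0}\Pi(k^0)\ll(1+\Nm\mathfrak P/C)\max|\hat\Pi|.
\]
If the four moduli are distinct, this is $\ll(1+P^4/C)P^{-2}$. If exactly three are distinct, two indices are isolated and it is $\ll(1+P^3/C)P^{-1}$. As $C=P^3$, both bounds are $O(1/P)$. Hence \eqref{cube} is $O(1/P)$.
\end{proof}

\begin{proposition}\label{bilinear}
Let $D,\tilde D$ be dual sums of length $M=TW^2$, and let $|\kappa|,|\tilde\kappa|\asymp X^{1/2}$. Then
\[
\sum_{c\in\mathcal C}\Big|\sideset{}{^*}\sum_dK_c(d)\,D\Big(\frac dc,\frac\kappa{c_1}\Big)\tilde D\Big(\frac dc,\frac{\tilde\kappa}{c_1}\Big)\Big|\lesssim CM^2R^{-1/4}.
\]
\end{proposition}

\begin{proof}
The complex conjugate of a dual sum is a dual sum evaluated at $-\lambda$. We may therefore prove the bound with $\tilde D$ conjugated. We remove the absolute values by means of coefficients $\varepsilon(c)$ of modulus one.

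\emph{Step 1: an operator for each short interval.}
Divide $[C,2C]$ into $\asymp C/R$ intervals $I$ of length $\asymp R$. Each $I$ contains $c_1$ for $O(R)$ elements $c\in\mathcal C$. Choose $s$ in the closure of $I$ minimizing $\|D(\cdot,\kappa/s)\|_4$, and put $D_I=D(\cdot,\kappa/s)$ and $\tilde D_I=\tilde D(\cdot,\tilde\kappa/s)$. Since $M/U=W$, \eqref{fourthcont} and H\"older's inequality give
\begin{equation}\label{sumI}
\sum_I\|D_I\|_4\lesssim\frac CRM^{1/2}W^{1/4}.
\end{equation}

Fix $I$. Let $0\le w\le1$ be a smooth cutoff on $F_\infty$, adapted to the region $|m_1|\asymp M$, $|m_v|\ll X^\epsilon$, and equal to $1$ on the frequencies of $D$ and $\tilde D$. For $c_1\in I$ define
\[
\varphi_{c,d}(\xi)=M^{-1/2}\sum_{m\in\mathfrak M}w(m)\,\ee\Big(m\Big(\xi-\frac dc\Big)\Big)\,e\Big(\Big(\frac\kappa s-\frac\kappa{c_1}\Big)|m_1|^{1/2}\Big),
\]
and define $\tilde\varphi_{c,d}$ in the same way from $\tilde\kappa$. Then $D(d/c,\kappa/c_1)=M^{1/2}\langle D_I,\varphi_{c,d}\rangle$. On $L^2(\T)$ put
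\[
A_cG=\varepsilon(c)\sideset{}{^*}\sum_dK_c(d)\langle G,\varphi_{c,d}\rangle\tilde\varphi_{c,d},\qquad A=\sum_{c\in\mathcal C,\ c_1\in I}A_c.
\]
The contribution of $I$ to our sum is
\begin{equation}\label{contrib}
M\langle AD_I,\tilde D_I\rangle\lesssim M^{3/2}\|AD_I\|_2.
\end{equation}

\emph{Step 2: localization.}
For $\theta>0$ let $\Omega(\theta)$ denote the image in $\T$ of a box $|\xi_1|\ll\theta$, $|\xi_v|\ll1$ $(v\ge2)$. The constants may grow from one occurrence to the next. The last phase in the definition of $\varphi_{c,d}$ has $m_1$-derivative
\[
\ll X^{1/2}RC^{-2}M^{-1/2}=R/(CW)=:\theta,
\]
and $\theta M\ge R$. By Poisson summation in $m$ and integration by parts, $\varphi_{c,d}(\xi)$ is negligible unless $\xi-d/c\in\Omega(\theta)$. In the same way $\langle\varphi_{c,d},\varphi_{c',d'}\rangle$ is negligible unless $d/c-d'/c'\in\Omega(\theta)$. Both statements also hold for $\tilde\varphi$.

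The integral kernel of $A^*A$ is therefore negligible unless $\xi-\xi'\in\Omega(\theta)$. The integral of $|D_I(\xi)D_I(\xi')|^2$ over this set is $O(\theta\|D_I\|_4^4)$. Cauchy--Schwarz gives, up to a negligible term,
\begin{equation}\label{band}
\|AD_I\|_2^4=\langle A^*AD_I,D_I\rangle^2\ll\theta\,\|D_I\|_4^4\,\Tr(A^*AA^*A).
\end{equation}

\emph{Step 3: the trace.}
We show that
\begin{equation}\label{trace}
\Tr(A^*AA^*A)=\sum_{c^1,\dots,c^4}\Tr\big(A_{c^1}^*A_{c^2}A_{c^3}^*A_{c^4}\big)\lesssim CR^2.
\end{equation}
By orthogonality in $d$, and since $M\ge C$,
\[
\sideset{}{^*}\sum_d|\langle G,\varphi_{c,d}\rangle|^2\lesssim\frac CM\Big(1+\frac MC\Big)\|G\|_2^2\ll\|G\|_2^2,
\]
and similarly for $\tilde\varphi$. Thus $A_c$ has norm $\lesssim1$ and rank $O(C)$, and each trace in the sum is $\lesssim C$. This suffices for the $O(R^2)$ quadruples with at most two distinct moduli.

Suppose now that at least three moduli are distinct. Up to a factor of modulus one, the trace equals
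\[
\sum_{d^j\in\nu\OO/\nu c^j\OO}\mathcal G(d^1,\dots,d^4)\prod_{j=1}^4K_{c^j}^\pm(d^j).
\]
Here $\mathcal G$ is a product of four inner products as in Step 2, linking cyclically consecutive indices. Replacing every $d^j$ by $d^j+\nu k$ does not change the sum. We do this and average over the variable $k$ of Lemma \ref{corr}.

The shift changes $d^j/c^j-d^1/c^1$ by $\nu k(1/c^j-1/c^1)\in\Omega(R/C)$. Hence a quadruple $(d^j)$ contributes negligibly for all $k$, unless $d^j/c^j-d^1/c^1\in\Omega(R/C)$ for each $j$. This leaves $O(CR^3)$ quadruples. For each of them, write the four inner products as sums over $m$. This expresses $\mathcal G(d^1+\nu k,\dots,d^4+\nu k)$ as a linear combination of functions $\ee(\zeta k)$, with coefficients of total absolute value $\lesssim1$. By Lemma \ref{corr} the trace is
\[
\lesssim CR^3P^{-1/16}=CR^{-2}.
\]
There are $O(R^4)$ quadruples of moduli, so \eqref{trace} follows.

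By \eqref{contrib}, \eqref{band} and \eqref{trace}, the interval $I$ contributes
\[
\lesssim M^{3/2}R^{3/4}W^{-1/4}\|D_I\|_4
\]
and a negligible term. Summing with \eqref{sumI} proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofs}

\begin{proof}[Proof of Proposition \ref{thetaprop}]
We may integrate over $\T$. By Proposition \ref{replace} it remains to bound \eqref{defI} for $G(\xi)=f(\xi)\tilde f(\xi)\ee(-h\xi)$. Apply Lemma \ref{model} to both factors, with $S=C$, $\Delta=\Delta_1$ and $c,d$ from Lemma \ref{poisson}(ii). Its error terms change $G$ by $O(X^{1/5}(|f|+|\tilde f|)+X^{2/5})$. By \eqref{L2} and $\mathcal I\lesssim1$, they contribute $\lesssim X^{1/5}Y^{1/2}\ll Y/Z$.

For fixed $\beta$ and fixed values of the two parameters $\tau$, the main terms have the form treated in Proposition \ref{bilinear}. They contribute
\[
\lesssim\frac1L\cdot\frac{Y^2}{C^2U}\cdot CM^2R^{-1/4}\lesssim CTW^3R^{-1/4}=YZ^{169/4}C^{-1/960}.
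\]
By \eqref{YZ} we have $C=Z^{140000/3-1/12}$, so $C^{1/960}>Z^{48}$. The last expression is therefore less than $Y/Z$.
\end{proof}

This completes the proof of Theorem \ref{short}.

\begin{proof}[Proof of Theorem \ref{main}]
We drop the geodesics from the notation. Let $w\ge0$ be smooth, supported in $[-1,1]$ and of integral one. Put
\[
N_Y(x)=\int N(x-Yt)w(t)\,dt,\qquad E_Y(x)=\int E(x-Yt)w(t)\,dt.
\]
As $w'$ has integral zero, Theorem \ref{short} gives
\[
N_Y''(x)=\frac1{Y^2}\sum_{\gamma\in H_1\backslash\Gamma/H_2}w'\Big(\frac{x-B(\gamma)}Y\Big)\lesssim\frac1{YZ}\qquad(X/2\le x\le2X).
\]
The main term has first derivative $O(1)$ and second derivative $O(1/X)$. Hence $E_Y''\lesssim(YZ)^{-1}$ in the same range.

Let $Y_1=YZ^{1/2}$ and $x_0=X\pm Y$. We apply Taylor's formula at $x_0$, and then Cauchy--Schwarz with Theorem \ref{meansq} (Remark \ref{pair} for two geodesics). This yields
\[
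E_Y(x_0)\lesssim\frac1{Y_1}\int_{x_0-Y_1}^{x_0+Y_1}|E_Y(x)|\,dx+\frac{Y_1^2}{YZ}\lesssim XY_1^{-1/2}+Y=2Y.
\]
Since $N$ is non-decreasing, $N_Y(X-Y)\le N(X)\le N_Y(X+Y)$. We conclude that
\[
E(X)\lesssim Y=X^{2/3-1/840000},
\]
and the theorem follows on taking $\epsilon$ small enough.
\end{proof}

\appendix
\section{Exponential integrals and sums}

For $\chi\in C_c^\infty(\R)$ and $u=(u^+,u^-)\in\R^2$ let
\begin{equation}\label{sigma}
\sigma(u)=\int_\R\chi(t)\,e\big(\mp(u^+e^{-t}+u^-e^t)\big)dt,
\end{equation}
where the sign is opposite to that in $Q=\pm u^+u^-$. For $u\ne0$ the method of stationary phase gives $\sigma(u)\ll|u|^{-1/2}$ and
\begin{equation}\label{stat}
\sigma(u)=\frac{\chi\big(\frac12\log(u^+/u^-)\big)}{(4u^+u^-)^{1/4}}\,e\Big(\mp\operatorname{sgn}(u^+)\Big(2\sqrt{u^+u^-}+\frac18\Big)\Big)+O(|u|^{-3/2}).
\end{equation}
The main term is omitted if $u^+u^-\le0$. It vanishes unless $u^+u^-\asymp|u|^2$.

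Let $k^1,\dots,k^4$ be independent random variables, and let $k^{j,0},k^{j,1}$ be independent copies of $k^j$. Let $\eta,b_1,\dots,b_4$ be functions of $(k^1,\dots,k^4)$ bounded by $1$, with $b_j$ independent of the $j$-th argument. Four applications of Cauchy--Schwarz give
\begin{equation}\label{box}
|\mathbb E\,\eta\,b_1b_2b_3b_4|^{16}\le\mathbb E\prod_{\iota\in\{0,1\}^4}\eta^{(\iota)}(k^{1,\iota_1},\dots,k^{4,\iota_4}),
\end{equation}
where $\eta^{(\iota)}$ is $\eta$ if $\iota_1+\dots+\iota_4$ is even and $\bar\eta$ if it is odd.

Let $p$ be prime. Let $t_1,\dots,t_r\in\mathbb F_p$ be distinct, and let $g_0,\dots,g_r\in\mathbb F_p$ with $g_1,\dots,g_r$ not all zero. Weil's bound for rational functions, see \cite[Th.~2]{MM}, gives
\begin{equation}\label{weil}
\sum_{\substack{z\in\mathbb F_p\\z\ne-t_1,\dots,-t_r}}e\Big(\frac1p\Big(g_0z+\sum_{j=1}^rg_j(z+t_j)^{-1}\Big)\Big)\ll_rp^{1/2}.
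\end{equation}

\end{document}
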